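\documentclass[11pt]{amsart}
\usepackage{amssymb,bm,enumitem}
\setlist[enumerate,1]{leftmargin=.4in,label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{crl}[thrm]{Corollary}
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exam}[thrm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\al}{\alpha}\nc{\be}{\beta}\nc{\ga}{\gamma}\nc{\del}{\delta}
\nc{\la}{\lambda}\nc{\La}{\Lambda}\nc{\om}{\omega}\nc{\Ups}{\Upsilon}
\nc{\K}{\mathbb K}\nc{\Q}{\mathbb Q}\nc{\ot}{\otimes}\nc{\tl}{\tilde}
\nc{\R}{\mathcal R}\nc{\C}{\mathcal C}\nc{\Ug}{U^{\ge0}}
\nc{\cs}{{\bm c,\bm s}}\nc{\cz}{{\bm c,\bm 0}}\nc{\Ins}{I_{\rm ns}}
\nc{\id}{\mathrm{id}}\nc{\Ad}{\mathrm{Ad}}\nc{\ad}{\mathrm{ad}}
\nc{\Hom}{\mathrm{Hom}}\nc{\vv}{\mathsf v}

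\begin{document}

\title[Reflection matrices of affine type]{Reflection matrices of affine type:\\ the complete classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all invertible solutions of the parameter-dependent reflection equation for every irreducible finite-dimensional representation of every quantum affine algebra, twisted or untwisted. Each solution is built from a generalized Satake diagram. It is either the intertwiner of a quantum pair algebra, whose parameters may be of generalized $q$-Onsager type, or the conjugate of a weight-preserving intertwiner by a product of $q$-exponentials attached to a chain of orthogonal roots. This parametrization is bijective. For the vector representation we deduce the conjecture of Regelskis and Vlaar that sparse symmetric K-matrices come from quasistandard quantum pair algebras.
\end{abstract}

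\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The reflection equation}

Let $U$ be a quantum affine algebra at level zero, with universal R-matrix $\R$, and let $V$ and $V'$ be irreducible finite-dimensional $U$-modules. A K-matrix is an invertible map $K(u):V_u\to V'_{1/u}$, depending on a spectral parameter $u$, that satisfies the reflection equation \cite{Ch,Sk}
\begin{equation}\label{RE}
\R_{21}\,K_1(u)\,\R\,K_2(v)=K_2(v)\,\R_{21}\,K_1(u)\,\R
\end{equation}
on $V_u\ot V_v$. The choices $V'=V$ and $V'=V^*$ give the untwisted and the twisted reflection equation. Their solutions describe integrable boundaries of spin chains built from $V$.

\subsection{Known solutions and known classifications}

Solutions of \eqref{RE} can be found as intertwiners of coideal subalgebras \cite{DM}, in particular of the quantum symmetric pairs of Letzter and Kolb \cite{Le,Ko}. Regelskis and Vlaar \cite{RV1} enlarged this class to the quantum pair (QP) algebras $B_\cs$, which are attached to generalized Satake diagrams $(X,\tau)$. Their main result \cite[Thm.~9.3]{RV1} lists the intertwiners for the vector representation in types ${\rm A}^{(1)}_n$, ${\rm B}^{(1)}_n$, ${\rm C}^{(1)}_n$ and ${\rm D}^{(1)}_n$, on the basis of computations for $n\le15$. They conjectured that the list contains every solution that is symmetric up to a diagonal conjugation and has at most two nonzero entries in each row and column \cite[Conj.~9.7]{RV1}. Appel and Vlaar \cite{AV1,AV2}, building on \cite{BW,BK}, later proved that in untwisted affine type every QP algebra yields a trigonometric K-matrix on every irreducible module.

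Much less is known in the converse direction. The vector representation in type ${\rm A}^{(1)}_n$ was treated in \cite{RV2} by solving the equations entry by entry. For the constant equation see \cite{Mu}, and for recent work in the graded setting see \cite{AM,RS}. In types B, C and D there are large families of solutions \cite{MLS,RV1}, but we know of no classification, even for the vector representation.

\subsection{Summary of present work}

We prove the converse for all affine types and all irreducible modules, with no assumption of symmetry, sparseness or rationality. Our main result, Theorem \ref{T:main}, says that the K-matrices are, up to scalar factors, exactly the maps
\[
\pi'_{1/u}(g)\,K_\cs(u)\,\pi_u(g)^{-1},\qquad g=\prod_{\be\in\Theta}\exp_\be(t_\be x_\be).
\]
Here $K_\cs$ is the unique intertwiner of an algebra $B_\cs(X,\tau)$ whose parameters obey explicit constraints. The set $\Theta$ is a chain of orthogonal roots, and it is empty unless $I\setminus X$ is a single $\tau$-orbit. Different data give different solutions. The conjecture of \cite{RV1} then follows (Corollary \ref{C:conj}).

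The proof studies the largest coideal subalgebra intertwined by a given solution. Attaching a coideal subalgebra to a solution is a standard step \cite{DM,KS}, and recovering its generators from the coideal property goes back to Letzter \cite{Le}. Our analysis of its Borel part follows Heckenberger and Schneider \cite{HS}. Orthogonal roots appear for a similar reason in the work of Heckenberger and Kolb \cite{HK}, and triangular solutions for $\widehat{\mathfrak{sl}}_2$ were built from $q$-exponentials by Tsuboi \cite{Ts}. The main new points are that invertibility forces the subalgebra to be large, and that two elementary moves on solutions reduce it to a QP algebra. For existence we rely on the quasi K-matrix of \cite{AV1}.

\subsection{Outline}

Section \ref{S:QG} introduces the algebras and Section \ref{S:K} studies their intertwiners. In Section \ref{S:B} we start from an arbitrary solution and recover a QP algebra. Section \ref{S:class} contains the classification and Section \ref{S:vec} applies it to the vector representation.

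\section{Quantum groups and quantum pair algebras}\label{S:QG}

\subsection{Quantum affine algebras}

Let $\K$ be an algebraic closure of $\mathbb C(q)$, with a fixed choice of rational powers of $q$. Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix of affine type, twisted or untwisted. It comes with simple roots $\al_i$, reflections $r_i$, a root lattice $Q\supset Q^+$, an invariant form $(\cdot,\cdot)$ and the basic imaginary root $\del=\sum_ia_i\al_i$. Fix a node $0$ with $a_0=1$. Let $P$ be the lattice of integral weights in $\Q Q/\Q\del$. The form is positive definite on $P$. We write $\bar\mu\in P$ for the image of $\mu\in Q$.

The Hopf algebra $U$ has generators $x_i,y_i$ ($i\in I$) and $k_\la$ ($\la\in P$) and the Drinfeld--Jimbo relations, with $q_i=q^{(\al_i,\al_i)/2}$ and $k_i=k_{\bar\al_i}$. The coproduct is
\[
\Delta(x_i)=x_i\ot1+k_i\ot x_i,\qquad \Delta(y_i)=y_i\ot k_i^{-1}+1\ot y_i,\qquad\Delta(k_\la)=k_\la\ot k_\la,
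\]
and the counit is $\epsilon$. The algebra $U=U^+U^0U^-$ is $Q$-graded. Put $\Ug=U^+U^0$, $U^{\le0}=U^0U^-$ and $\tl x_i=x_ik_i^{-1}$. For $X\subseteq I$ let $U_X$ be generated by the $x_i,y_i,k_i^{\pm1}$ with $i\in X$, and put $U^\pm_X=U_X\cap U^\pm$. For a subgroup $\La\subseteq P$ let $\K[\La]$ be the span of the $k_\la$ with $\la\in\La$. We use the following standard facts.
\begin{enumerate}
\item The skew derivations $\partial_i$ of $U^+$ are defined by $\Delta(e)=e\ot1+\sum_i\partial_i(e)k_i\ot x_i+\cdots$. They satisfy $\partial_i(ee')=q^{(\al_i,\mu)}\partial_i(e)e'+e\,\partial_i(e')$ for $e'\in U^+_\mu$, and their joint kernel is $\K$ \cite[1.2.13, 1.2.15]{Lu}.
\item Lusztig's operator $T_i=T''_{i,1}$ acts compatibly on $U$ and on modules. We have $T_i(y_i)=-k_i^{-1}x_i$, $T_i(x_ik_i)=-y_i$, $\ker\partial_i\subseteq T_i(U^+)$ and
\begin{equation}\label{DT}
\Delta(T_i)=(T_i\ot T_i)L_i,\qquad L_i\in1+\textstyle\prod_{m\ge1}\K\,y_i^m\ot x_i^m
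\end{equation}
\cite[5.3.4, 37.3.2, 38.1.6]{Lu}.
\item We have $\R=q^\Omega\sum_{\mu\in Q^+}\R_\mu$, where $q^\Omega$ acts on weights $(\la,\la')$ by $q^{(\la,\la')}$, $\R_\mu\in U^+_\mu\ot U^-_{-\mu}$, $\R_0=1$ and $\R_{\al_i}=(q_i-q_i^{-1})x_i\ot y_i$. Moreover $\R\Delta^{\rm op}(a)=\Delta(a)\R$, $(\Delta\ot\id)\R=\R_{23}\R_{13}$ and $(\id\ot\Delta)\R=\R_{12}\R_{13}$.
\end{enumerate}

By a \emph{module} we mean a finite-dimensional weight module with weights in $P$. Throughout, $(V,\pi)$ and $(V',\pi')$ are nontrivial irreducible modules. Their weights span $\Q P$, by Weyl group invariance, so every $x_i$ and every $y_i$ acts on them by a nonzero operator. The shifted module $(V_u,\pi_u)$ is obtained by replacing $x_0,y_0$ with $ux_0,u^{-1}y_0$.

\begin{lemma}\label{L:Schur}
Let $Y$ be a linear map between two modules.
\begin{enumerate}
\item If $Y$ commutes with $x_i$ and $k_i$, then it commutes with $y_i$ and $T_i$.
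\item If $Y$ commutes with all $y_i$, or with all $x_i$, then it is $U$-linear.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear maps form a module. In a finite-dimensional $U_q(\mathfrak{sl}_2)$-module, a vector of weight zero killed by one of $x_i,y_i$ is killed by both. This gives (i). If $Y$ commutes with all $y_i$, each of its weights $\mu$ satisfies $(\mu,\al_i)\le0$ for all $i$. Since $(\mu,\del)=0$ we get $\mu=0$, so $Y$ commutes with all $x_i$. The other case is symmetric.
\end{proof}

\subsection{Quantum pair algebras}

Let $X\subsetneq I$ and let $w_X$ be the longest element of the finite Weyl group $W_X$. Let $\tau$ be an involutive diagram automorphism with $\al_{\tau(i)}=-w_X\al_i$ for $i\in X$. Put $\theta=-w_X\tau$, let $P^\theta$ be its fixed lattice in $P$, and put
\[
\Ins=\{j\notin X\mid \tau(j)=j\text{ and }a_{ij}=0\text{ for all }i\in X\}.
\]
Let $\deg\mu$ be the sum of the coefficients in $\mu\in Q$ of the $\al_j$ with $j\notin X$. As $\deg\del>0$, an element $\mu$ is determined by $\bar\mu$ and $\deg\mu$. Hence $j\in\Ins$ if and only if $\theta\bar\al_j=-\bar\al_j$.

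The $(-1)$-eigenspace of $\theta$ in $\Q Q$ contains $\del$, and its dimension is the number of $\tau$-orbits in $I\setminus X$. So $P^\theta=P$ precisely if there is only one orbit. If there are several, no $\bar\al_j$ with $j\notin X$ lies in $P^\theta$, because $\al_j+w_X\al_{\tau(j)}$ is not a multiple of $\del$.

\begin{defn}\label{D:datum}
A \emph{datum} $(X,\tau,\cs)$ consists of $(X,\tau)$ as above, $\bm c\in(\K^\times)^{I\setminus X}$ and $\bm s\in\K^{I\setminus X}$, with $s_j=0$ for $j\notin\Ins$. The algebra $B_\cs$ is generated by $U_X^+$, $\K[P^\theta]$ and
\[
b_i=y_i\quad(i\in X),\qquad b_j=y_j-c_jT_{w_X}(x_{\tau(j)})k_j^{-1}-s_jk_j^{-1}\quad(j\notin X).
\]
The datum is \emph{admissible} if the following conditions hold.
\begin{enumerate}[label=(A\arabic*),leftmargin=.5in]
\item If $i\in X$, $j\notin X$ and $\theta\al_j=-\al_i-\al_j$, then $a_{ji}\ne-1$.
\item If $j\notin X$ has no neighbour in $X$ and $a_{j\tau(j)}=0$, then $c_j=c_{\tau(j)}$.
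\item If $i,j\in\Ins$ and $a_{ij}$ is odd, then
\[
s_j\prod_{1\le m\le|a_{ij}|,\ m\text{ odd}}\bigg(s_i^2-q_ic_i\Big(\frac{q_i^{m/2}+q_i^{-m/2}}{q_i-q_i^{-1}}\Big)^2\bigg)=0.
\]
\end{enumerate}
\end{defn}

Condition (A1) defines generalized Satake diagrams \cite{RV1}, (A2) is Kolb's condition on $\bm c$, and (A3) is the constraint of Baseilhac and Belliard \cite{BB}, imposed on $\Ins$. For every datum $B_\cs$ is a right coideal, since by \cite[Prop.~5.2]{Ko} and its proof
\begin{equation}\label{Db}
\Delta(b_j)-b_j\ot k_j^{-1}\in U_X^+\K[P^\theta]\ot U.
\end{equation}
For $k\notin X$ the space $M_k=\ad(U_X^+)(x_k)$ is a simple $\ad(U_X)$-module with highest weight vector $T_{w_X}(x_k)$ \cite[Lem.~3.5]{Ko}.

Let $\om$ be the involution $x_i\leftrightarrow-y_i$, $k_\la\mapsto k_{-\la}$. Let $\xi$ act on vectors of weight $\la$ by $q^{(\la,\theta\la)/2}$. For a character $\chi$ of $Q$, let $\Ad(\chi)$ multiply $U_\mu$ by $\chi(\mu)$. As in \cite{AV1}, there is a unique $\chi$ for which the automorphism $\phi=\Ad(\xi)\,T_{w_X}\,\tau\,\om\,\Ad(\chi)$ satisfies
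\[
\phi|_{U_X}=\id,\qquad\phi(k_\la)=k_{\theta\la},\qquad\phi(y_j)=-c_jT_{w_X}(x_{\tau(j)})k_j^{-1}\quad(j\notin X).
\]

\begin{defn}
A datum is \emph{compatible} with $(V,V')$ if $V$ is isomorphic to the pullback $\phi^*V'$.
\end{defn}

Now $\xi T_{w_X}$ acts on $V'$, and $\Ad(\chi)$ only shifts the spectral parameter. So compatibility requires $V$ to be a shift of $(\tau\om)^*V'$, and then constrains the single product $\prod_jc_j^{a_j}$.

For distinct $i,j\in\Ins$ define a polynomial in noncommuting variables $\mathsf a,\mathsf b$ by
\[
\rho_{ij}(\mathsf a,\mathsf b)=(L-R)^{d}\prod_m\big(L^2-(q_i^m+q_i^{-m})LR+R^2+q_ic_i[m]_{q_i}^2\big)\,\mathsf b .
\]
Here $L,R$ are left and right multiplication by $\mathsf a$, the product is over $0<m\le|a_{ij}|$ with $m\equiv a_{ij}\bmod2$, and $d$ is $1$ for even $a_{ij}$ and $0$ for odd $a_{ij}$. The top-degree part of $\rho_{ij}$ is the quantum Serre polynomial. Condition (A3) says that $\rho_{ij}(-s_i,-s_j)=0$ for all $i,j$. The next lemma is essentially in \cite{BB}.

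\begin{lemma}\label{L:Serre}
We have $\rho_{ij}(b_i,b_j)=\rho_{ij}(-s_i,-s_j)\,k_i^{a_{ij}-1}k_j^{-1}$.
\end{lemma}

\begin{proof}
Write $b_i^0,b_j^0$ for the generators with $\bm s=\bm0$. Under the right adjoint action $\triangleleft$ of $U_{\{i\}}$, each of $y_j$ and $\tl x_j$ generates a simple module of dimension $1-a_{ij}$. Also $Zb_i^0=b_i^0(Z\triangleleft k_i^{-1})+Z\triangleleft b_i^0$ for all $Z\in U$. Put $L=\kappa(\zeta+\zeta^{-1})$ with $\kappa^2=q_ic_i/(q_i-q_i^{-1})^2$. On such a module the eigenvalues of $b_i^0+Lk_i^{-1}$ are $\kappa(q_i^m\zeta+q_i^{-m}\zeta^{-1})$ for $m=a_{ij},a_{ij}+2,\dots,-a_{ij}$ \cite[Thm.~4.3]{Kw}. The Cayley--Hamilton theorem therefore gives $\rho_{ij}(b_i^0,b_j^0)=0$.

Now consider
\[
\rho_{ij}(\mathsf a\ot k_i^{-1}+1\ot b_i^0,\ \mathsf b\ot k_j^{-1}+1\ot b_j^0)-\rho_{ij}(\mathsf a,\mathsf b)\ot k_i^{a_{ij}-1}k_j^{-1}.
\]
It vanishes at $(\mathsf a,\mathsf b)=(b_i^0,b_j^0)$, where the first term is $\Delta\rho_{ij}(b_i^0,b_j^0)$. It only involves words of length at most $1-a_{ij}$ containing $\mathsf b$ at most once. Such words in $y_i,y_j$ are linearly independent, hence so are those in $b_i^0,b_j^0$. Thus the expression is identically zero, and we may set $(\mathsf a,\mathsf b)=(-s_i,-s_j)$.
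\end{proof}

\section{K-matrices and the reflection equation}\label{S:K}

\subsection{Reflection equation}

\begin{defn}
A \emph{K-matrix} is an invertible $K(u)\in\Hom(V,V')((u))$ for which \eqref{RE} holds as an identity of maps $V_u\ot V_v\to V'_{1/u}\ot V'_{1/v}$.
\end{defn}

Each $\R$ in \eqref{RE} acts as a power series in $u/v$ or $uv$. For $V'=V$ and $V'=V^*$ its scalar normalization cancels, and we obtain the untwisted and twisted equations of \cite[\S6.1]{RV1}. Let $\check\R$ be the module map obtained by applying the flip and then $\R$. Then \eqref{RE} is equivalent to
\begin{equation}\label{bRE}
\check\R\,K_1(u)\,\check\R\,K_1(v)=K_1(v)\,\check\R\,K_1(u)\,\check\R .
\end{equation}
For any $K\in\Hom(V,V')((u))$ we consider the subalgebra
\[
\C(K)=\{b\in U\mid K(u)\,\pi_u(b)=\pi'_{1/u}(b)\,K(u)\}.
\]
A \emph{weight} of $K$ is an element $\la\in P$ such that $K$ has a nonzero component from some weight $\mu$ to the weight $\mu+\la$.

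\subsection{Boundary intertwining equation}

Fix a datum. We call $K$ an \emph{intertwiner} if $B_\cs\subseteq\C(K)$. Let $V_{[z]}$ be $V$ with $U_\mu$ rescaled by $z^{\deg\mu}$. For $u=z^{\deg\del}$, multiplying the weight spaces by suitable powers of $z$ identifies $V_u$ with $V_{[z]}$ and $V'_{1/u}$ with $V'_{[1/z]}$. Let $\tl K(z)$ be the map that corresponds to $K\neq0$, normalized by a power of $z$ so that $\tl K(z)=J+O(z)$ with $J\ne0$. For $j\notin X$, the element $b_j$ acts on $V_{[z]}$ as
\[
z^{-1}y_j-s_jk_j^{-1}+z\,\phi(y_j).
\]
The following leading-term argument is modelled on \cite{AV2}.

\begin{lemma}\label{L:lead}
Let $K\ne0$ be an intertwiner.
\begin{enumerate}
\item The map $J$ is an isomorphism $V\to\phi^*V'$. Thus the datum is compatible and $K$ is invertible. Moreover $K$ is unique up to a scalar and can be chosen rational in $u$.
\item We have $k_\la\in\C(K)$ if and only if $\la\in P^\theta$. For $j\notin X$, neither $y_j$ nor any $\tl x_j+sk_j^{-1}$ with $s\in\K$ lies in $\C(K)$.
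\item The datum is determined by $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lowest order of the equation for $b_j$ reads $J\pi(y_j)=\pi'(\phi(y_j))J$, for every $j\in I$. By Lemma \ref{L:Schur}, $J$ is a nonzero module map, hence an isomorphism, and it is unique up to a scalar. So the intertwiners form a space of dimension one. They are defined by linear equations over $\K(u)$, which proves (i).

If $k_\la\in\C(K)$ then $\pi'(k_\la)J=J\pi(k_\la)=\pi'(k_{\theta\la})J$, so $\theta\la=\la$. For the other elements in (ii), the lowest order would give $J\pi(y_j)=0$ or $\pi'(\tl x_j)J=0$. By (ii), $K$ determines $X$ and $\theta$, hence $\tau$. Then $J$ determines $\bm c$. Finally $\bm s$ is determined because $k_j^{-1}\notin\C(K)$ for $j\in\Ins$.
\end{proof}

When a nonzero intertwiner exists we denote it by $K_\cs$.

\begin{prop}\label{P:adm}
If $K_\cs$ exists, the datum is admissible.
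\end{prop}

\begin{proof}
We show that if a condition fails, then $B_\cs$ contains some $k_{-\bar\la}$ with $\theta\bar\la=-\bar\la\ne0$. This contradicts Lemma \ref{L:lead}(ii). For (A3) use Lemma \ref{L:Serre} and $\la=(1-a_{ij})\al_i+\al_j$, noting that $(\la,\al_i)>0$. In the situation of (A2) we have
\[
(q_j-q_j^{-1})[b_j,b_{\tau(j)}]=c_{\tau(j)}k_jk_{\tau(j)}^{-1}-c_jk_j^{-1}k_{\tau(j)}+(c_j-c_{\tau(j)})k_j^{-1}k_{\tau(j)}^{-1},
\]
and we take $\la=\al_j+\al_{\tau(j)}$. If (A1) fails, then $a_{ij}=a_{ji}=-1$ and $b_j=y_j-c_j(x_ix_j-q_i^{-1}x_jx_i)k_j^{-1}$. Put
\[
b'=y_ib_j-q_ib_jy_i=y_iy_j-q_iy_jy_i-c_jx_jk_i^{-1}k_j^{-1}.
\]
In $b_jb'-q_ib'b_j$ the cubic terms cancel by the Serre relations, and there remains
\[
b_jb'-q_ib'b_j=c_j\frac{1+q_i^2}{q_i-q_i^{-1}}(1-k_j^{-2})k_i^{-1}+c_j(q_i^2x_iy_i-y_ix_i).
\]
Here we take $\la=\al_i+2\al_j$.
\end{proof}

\begin{prop}\label{P:RE}
If $K_\cs$ exists, it is a K-matrix.
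\end{prop}

\begin{proof}
We follow the method of \cite{DM}. Write \eqref{bRE} for $\tl K$ on $V_{[z]}\ot V_{[tz]}=(V\ot V_{[t]})_{[z]}$. Both sides are invertible power series in $t$ and $z$. Both intertwine $B_\cs$, since it is a right coideal. So their ratio commutes with $B_\cs$.

The $U$-endomorphisms of $V\ot V_{[t]}$ are scalar. Indeed, in the grading where all $x_i$ have degree one, the leading coefficient in $t$ of an endomorphism commutes with all $x_i\ot1$ and $1\ot y_i$, and Lemma \ref{L:Schur} applies. Taking leading coefficients in $z$, as in Lemma \ref{L:lead}, we see that the ratio is a scalar $\zeta(t,z)$.

The two middle R-matrices have equal determinants. So do the two outer ones, because $V\cong\sigma^*V'$ for $\sigma=\tau\om\Ad(\chi)$, and $(\sigma\ot\sigma)\R=\R_{21}$. Hence $\zeta$ is a constant root of unity. Let $\vv\in V$ be a vector of weight $\mu$ killed by the $x_i$ with $i\in X$. At $t=z=0$ both sides send $\vv\ot\vv$ to $q^{(\mu,\mu)+(\mu,\theta\mu)}J\vv\ot J\vv$. Therefore $\zeta=1$.
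\end{proof}

\section{The coideal subalgebra of a K-matrix}\label{S:B}

\subsection{Generators}

Let $K$ be any K-matrix. Let $B=B(K)$ be the sum of all right coideals contained in $\C(K)$. It is a right coideal subalgebra. Put $B^+=B\cap\Ug$. We have $B\cap U^0=\K[\La]$, where $\La=\La(K)$ consists of the elements of $P$ orthogonal to all weights of $K$. Each of $k_\la$, $y_i$ and $\tl x_i+sk_i^{-1}$ spans a right coideal together with $1$, so it lies in $B$ as soon as it lies in $\C(K)$. Put
\[
X(K)=\{i\in I\mid x_i,k_i\in\C(K)\}.
\]
By Lemma \ref{L:Schur}(i), $U_{X(K)}\subseteq B$ and $K$ commutes with the $T_i$ for $i\in X(K)$. Consider
\begin{equation}\label{Sop}
S(u)=(\pi'_{1/u}\ot\id)(\R_{21})\,K_1(u)\,(\pi_u\ot\id)(\R)\in(\Hom(V,V')\ot U)((u)).
\end{equation}
Equation \eqref{RE} says that the matrix coefficients of $S$ lie in $\C(K)$. They span a right coideal, since $(\id\ot\Delta)S=\R_{31}S_{12}\R_{13}$. Hence they lie in $B$.

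\begin{prop}\label{P:gen}
\begin{enumerate}
\item For each $i\in I$ there is $e_i\in U^+$ with $b_i:=y_i+e_ik_i^{-1}\in B$. For any such choice, $B$ is a free left $B^+$-module on the words in the $b_i$ that correspond to a monomial basis of $U^-$.
\item For no $k\in I$ is $B$ contained in the subalgebra generated by $U^{\le0}$ and the $x_j$ with $j\ne k$.
\end{enumerate}
\end{prop}

\begin{proof}
Order $Q^+$ first by height and then lexicographically. Decompose $U=\bigoplus_\be\Ug U^-_{-\be}$ and call the top component of an element its leading term. Let $N_\be\subseteq\Ug\ot U^-_{-\be}$ consist of zero and the leading terms of degree $\be$ of elements of $B$. Put $Y_\be=\{f\mid1\ot f\in N_\be\}$. We claim that
\begin{equation}\label{Nbeta}
N_\be=B^+\ot Y_\be .
\end{equation}
Let $b\in B$ have leading term $\sum_lh_lf_l$, with the $f_l\in U^-_{-\be}$ linearly independent. The part of $\Delta(b)$ with second leg in $\Ug U^-_{-\be}$ is $\sum_l\Delta(h_l)(1\ot f_l)$, so $h_l\in B^+$. The part with first leg in $\Ug U^-_{-\be}$ is $\sum_l\Delta(h_l)(f_l\ot k_{-\bar\be})$. So $N_\be$ is a $\Ug$-subcomodule of $B^+\ot U^-_{-\be}$ for the coaction on the first factor. It is also a left $B^+$-module. As $\Ug$ is pointed, the quotient $N_\be/(B^+\ot Y_\be)$, if nonzero, contains the class of some $k_\la\ot f$ with $\la\in\La$ and $f\notin Y_\be$. Multiplying by $k_{-\la}$ gives $f\in Y_\be$, a contradiction. This proves \eqref{Nbeta}.

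Lift bases of the $Y_\be$ to $B$. By \eqref{Nbeta} these lifts form a basis of $B$ over $B^+$, and hence a basis of $\Ug B$ over $\Ug$. So the leading terms of $\Ug B$ lie in the spaces $\Ug\ot Y_\be$.

Now we use that $K$ is invertible. Solving \eqref{Sop} for its last factor shows that all coefficients of $(\pi_u\ot\id)(\R)$ lie in $\Ug B$. Since $\pi(x_i)\ne0$, one of them is a nonzero multiple of some $k_\la y_i$. Thus $y_i\in Y_{\al_i}$. If we choose the order so that $\al_i$ is the smallest simple root, this says that $B$ contains $y_i+h$ with $h\in\Ug$. Taking the coefficient of $k_i^{-1}$ in the second leg of $\Delta(y_i+h)$ gives $b_i$. Words in the $b_i$ have the corresponding words in the $y_i$ as leading terms, and (i) follows.

Solving \eqref{Sop} for its first factor shows in the same way that $x_k\in BU^{\le0}$. This gives (ii).
\end{proof}

\subsection{Moves}

For a real root $\be$ put $p=q^{(\be,\be)}$ and $\exp_\be(Z)=\sum_{m\ge0}Z^m/(m)_p!$, where $(m)_p=1+p+\dots+p^{m-1}$. If $g$ is a product of Lusztig operators and $q$-exponentials of root vectors, put
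\[
K^g(u)=\pi'_{1/u}(g)\,K(u)\,\pi_u(g)^{-1}.
\]

\begin{lemma}\label{L:move}
Let $K\in\Hom(V,V')((u))$ be invertible and assume one of the following.
\begin{enumerate}[label={\rm(M\arabic*)},leftmargin=.5in]
\item $g=T_i$ and $y_i\in\C(K)$. Equivalently, $\tl x_i\in\C(K^g)$.
\item $g=\exp_{\al_i}(tx_i)$ with $t\in\K^\times$, and $k_i\in\C(K)$. Equivalently, $k_i^{-1}+(1-q_i^{-2})t\tl x_i\in\C(K^g)$.
\end{enumerate}
Then $K^g$ is a K-matrix if and only if $K$ is.
\end{lemma}

\begin{proof}
The equivalences follow by conjugating $y_i$, respectively $k_i^{-1}$, by $g$. The operator $(g^{-1}\ot1)\Delta(g)$ equals $(1\ot T_i)L_i$ in the first case and $\exp_{\al_i}(tk_i\ot x_i)$ in the second. In both cases it commutes with $K_1$. Hence $(K^g)_1=\Delta(g)K_1\Delta(g)^{-1}$. Since $\Delta(g)$ commutes with $\check\R$, equation \eqref{bRE} for $K^g$ is the conjugate by $\Delta(g)$ of the same equation for $K$.
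\end{proof}

We call the passage from $K$ to $K^g$ in Lemma \ref{L:move} a \emph{move}. We say that $K$ is \emph{reduced} if $\C(K)$ contains an element $\tl x_i+sk_i^{-1}$ only when $i\in X(K)$. By Lemma \ref{L:lead}, every $K_\cs$ is reduced.

\begin{prop}\label{P:red}
Every K-matrix is obtained from a reduced one by finitely many moves. If $K$ is reduced, then $X=X(K)\neq I$ and $B^+=U_X^+\K[\La]$.
\end{prop}

\begin{proof}
\emph{Step 1: a finiteness property.} Suppose that a root vector $Z=T_{i_1}\cdots T_{i_{m-1}}(\tl x_{i_m})$ lies in $\C(K)$, and let $d$ be the coefficient of $\al_0$ in its root. Then $\pi'(Z)=u^{2d}K\pi(Z)K^{-1}$. The left side is a nonzero constant, so $d$ is bounded above in terms of the pole orders of $K^{\pm1}$ at $u=0$. Thus only finitely many positive roots arise in this way. In particular $X(K)\ne I$.

\emph{Step 2: an iteration.} We construct K-matrices $K^{(m)}$ and right coideal subalgebras $C_m$ with
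\[
\K[\La(K^{(m)})]\subseteq C_m\subseteq B(K^{(m)})\cap\Ug,
\]
starting from $K^{(1)}=K$ and $C_1=B^+$. By the coideal property, $C_m$ is spanned by elements $ek_\ga$ with $e\in U^+$, and with $ek_\ga$ it contains $\partial_i(e)k_ik_\ga$.

If $C_m\subseteq U^0$ we stop. Otherwise, applying skew derivations gives an element $(s+\sum_it_ix_i)k_\ga$ of $C_m$ with some $t_i\ne0$. We have $k_ik_\ga\in C_m$ whenever $t_i\ne0$, and two such indices $i,j$ are separated by conjugation with $k_ik_j^{-1}$. Hence $C_m$ contains some $\tl x_i+sk_i^{-1}$. If $s\ne0$ and $k_i\notin C_m$ we stop as well. In the remaining case $\tl x_i\in C_m$, and we put
\[
i_m=i,\qquad K^{(m+1)}=(K^{(m)})^{T_i^{-1}},\qquad C_{m+1}=T_i^{-1}(C_m)\cap\Ug .
\]
Then $K^{(m+1)}$ is a K-matrix, from which $K^{(m)}$ arises by (M1). Since $y_i\in T_i^{-1}(C_m)$, formula \eqref{DT} shows that $T_i^{-1}(C_m)$ is a right coideal. So $C_{m+1}$ has the required properties.

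The algebra $C_m$ is generated by $\tl x_i$ and $T_i(C_{m+1})$. To see this, let $ek_\ga\in C_m$ and let $l$ be maximal with $\partial_i^l(e)\ne0$. Then $h=\partial_i^l(e)k_i^lk_\ga$ lies in $C_m\cap T_i(\Ug)=T_i(C_{m+1})$. Subtracting a multiple of $h\tl x_i^l$ from $ek_\ga$ gives zero or lowers $l$.

The root vectors $Z_m=T_{i_1}\cdots T_{i_{m-1}}(\tl x_{i_m})$ lie in $C_1\subseteq\Ug$, so their roots are positive. Hence the word $i_1i_2\cdots$ is reduced and these roots are distinct. By Step 1 the iteration stops.

\emph{Step 3: the two outcomes.} Suppose it stops with $s\neq0$ and $k_i\notin C_m$. Then $\al_i$ is orthogonal to $\La(K^{(m)})$, as otherwise conjugation would separate $\tl x_i$ from $k_i^{-1}$. By Lemma \ref{L:move}, $K^{(m)}$ arises by (M2) from a K-matrix $K'$, and $\La(K')$ contains $\La(K^{(m)})$ and $\bar\al_i$. So $\La(K')$ has larger rank than $\La(K)$.

Suppose instead that it stops with $C_m\subseteq U^0$. Then $B^+$ is generated by $\K[\La]$ and $Z_1,\dots,Z_{m-1}$. Hence the $U^0$-component of any element of $B^+$ lies in $\K[\La]$. Let $\tl x_i+sk_i^{-1}\in B$. If $s\ne0$, it follows that $k_i\in B$. If $s=0$, take $b_i$ from Proposition \ref{P:gen}. The element $\tl x_ib_i-q_i^2b_i\tl x_i$ lies in $B^+$, and its $U^0$-component is
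\[
q_i^2\,\frac{1-k_i^{-2}}{q_i-q_i^{-1}} .
\]
So again $k_i\in B$. In both cases $i\in X(K)$, and $K$ is reduced.

The first assertion now follows by induction on the corank of $\La$. If $K$ is reduced, then inductively $i_m\in X$ and $K^{(m+1)}=K$. So the second outcome occurs and all $Z_m$ lie in $U_X$, which gives the last assertion.
\end{proof}

\subsection{Reduced K-matrices}

\begin{prop}\label{P:QP}
If $K$ is reduced, then $B(K)=B_\cs$ for a unique datum, and $K$ is a scalar multiple of $K_\cs$.
\end{prop}

\begin{proof}
Put $X=X(K)$. Let $\theta$ be the orthogonal involution of $\Q P$ with fixed space $\Q\La$, so that $\La=P^\theta$. Fix $i\notin X$ and $b=y_i+ek_i^{-1}\in B$ as in Proposition \ref{P:gen}. The coideal property gives
\begin{equation}\label{der}
\partial_j(e)k_jk_i^{-1}\in B^+=U_X^+\K[\La]\qquad\text{for all }j\in I.
\end{equation}
Write $e=e^{(0)}+e^{(1)}+\cdots$ according to $\deg$. By \eqref{der}, all $\partial_j$ kill $e^{(m)}$ for $m\ge2$, so these components vanish. Likewise $\partial_j(e^{(1)})=0$ for $j\in X$. If $e^{(0)}$ is not a scalar, \eqref{der} gives $k_i\in B$, and we subtract $e^{(0)}k_i^{-1}\in B$. So we may assume that $e^{(0)}=-s_i$ is a scalar.

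We may also assume that $b$ is an eigenvector for conjugation by $\K[\La]$. Then $\bar\mu+\bar\al_i$ is orthogonal to $\La$ for every $\mu\in Q^+$ occurring in $e$. In particular $s_i=0$ unless $\theta\bar\al_i=-\bar\al_i$.

Let $\mu$ occur in $e^{(1)}$, and let $k$ be the node outside $X$ in its support. Then $\partial_k(e)\ne0$, so $\bar\mu-\bar\al_i\in\La$ by \eqref{der}. It follows that $\bar\mu=-\theta\bar\al_i$. As $\deg\mu=1$, this determines $\mu$. Thus $e^{(1)}$ is homogeneous.

Next, $e^{(1)}\in M_k$. Indeed, $e^{(1)}=\sum_am_ae_a$ with $m_a\in M_k$ and $e_a$ running through a homogeneous basis of $U_X^+$. For $j\in X$ we have $\partial_j(M_k)=0$, so $\partial_j(m_ae_a)=m_a\partial_j(e_a)$. Applying products of these $\partial_j$ to the terms of maximal height shows that only $e_a=1$ occurs.

For $j\in X$ we have $(\mu,\al_j)=-(\al_i,\al_j)$, and therefore
\[
[x_j,b]=\ad(x_j)(e^{(1)})\,k_i^{-1}.
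\]
This element lies in $B^+$ and has $\deg=1$, so it vanishes. Hence $e^{(1)}$ is a multiple of the highest weight vector $T_{w_X}(x_k)$. Writing $k=\tau(i)$, we have shown that $B$ contains
\[
b_i=y_i-c_iT_{w_X}(x_{\tau(i)})k_i^{-1}-s_ik_i^{-1},\qquad\text{where }w_X\bar\al_{\tau(i)}=-\theta\bar\al_i\text{ if }c_i\ne0 .
\]

By Proposition \ref{P:gen}(i), $B$ is generated by $U_X$, $\K[\La]$ and these $b_i$. By Proposition \ref{P:gen}(ii), every $k\notin X$ equals $\tau(i)$ for some $i$ with $c_i\ne0$. So all $c_i$ are nonzero and $\tau$ permutes $I\setminus X$. Extend $\tau$ to $X$ by $-w_X$. Then $\bar\al_{\tau(i)}=-w_X\theta\bar\al_i$ for all $i\in I$. The isometries $w_X$ and $\theta$ are commuting involutions, so $\tau$ is an involutive diagram automorphism and $\theta=-w_X\tau$. We have obtained a datum with $B=B_\cs$. The remaining claims follow from Lemma \ref{L:lead}.
\end{proof}

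\section{Classification of K-matrices}\label{S:class}

\subsection{Existence of intertwiners}

We need the following result of Appel and Vlaar \cite[\S\S7--8]{AV1}, which holds for all symmetrizable Kac--Moody algebras; see also \cite{KY}.

\begin{thrm}[\cite{AV1}]\label{T:AV}
Assume {\rm(A1)} and {\rm(A2)}. There is a formal sum $\Ups=\sum\Ups_\mu$, taken over the $\mu\in Q^+$ with $\theta\mu=-\mu$, such that $\Ups_\mu\in U^+_\mu$, $\Ups_0=1$ and $\Ups b=\phi^{-1}(b)\Ups$ for all $b\in B_\cz$.
\end{thrm}

\begin{prop}\label{P:exist}
For an admissible and compatible datum, $K_\cs$ exists.
\end{prop}

\begin{proof}
Let $J:V\to\phi^*V'$ be an isomorphism. On $V_{[z]}$ the sum $\Ups$ is a power series in $z$, and $J\Ups$ is a nonzero intertwiner for $B_\cz$. The equations are linear over $\K(u)$, so $K_\cz$ exists. It is a reduced K-matrix, and $B(K_\cz)=B_\cz$ by Proposition \ref{P:QP}.

We pass to general $\bm s$ by means of a character, an idea used in \cite[\S3.5]{DK}. Let $b_i^0$ be the generators of $B_\cz$. Substitute $b_i^0,b_j^0$ in the Serre polynomial and remove leading terms as in Proposition \ref{P:gen}. This gives a relation $\rho_{ij}=0$ whose other terms are $B^+$-multiples of shorter words in $b_i^0,b_j^0$. We take it homogeneous for conjugation by $\K[P^\theta]$. For $i,j\in\Ins$ we take the polynomial of Lemma \ref{L:Serre}. Together with
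\[
k_\la b_i^0=q^{-(\la,\al_i)}b_i^0k_\la\quad(\la\in P^\theta),\qquad[x_l,b_i^0]=[x_l,y_i]\quad(l\in X),
\]
these relations reduce any element to the basis of Proposition \ref{P:gen}(i). So they present $B_\cz$ over $B^+$.

Define $\epsilon_{\bm s}$ to be $\epsilon$ on $U_X\K[P^\theta]$ and to send $b_j^0$ to $-s_j$ for $j\notin X$. It respects the displayed relations, because $\al_j$ is orthogonal to $P^\theta$ for $j\in\Ins$. If $i,j\notin\Ins$, it agrees with $\epsilon$ on $\rho_{ij}$. If exactly one of $i,j$ lies in $\Ins$, then $\rho_{ij}$ has nontrivial weight under $\K[P^\theta]$, so $\epsilon_{\bm s}$ kills each of its terms. If both do, it kills $\rho_{ij}$ by (A3). Hence $\epsilon_{\bm s}$ is a character of $B_\cz$.

By \eqref{Db}, the homomorphism $\psi=(\epsilon_{\bm s}\ot\id)\Delta$ fixes $B^+$ and sends $b_j^0$ to $b_j$. It preserves leading terms, so it is an isomorphism $B_\cz\to B_\cs$. Let $S$ be the operator \eqref{Sop} of $K_\cz$. Its coefficients lie in $B_\cz$, and
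\[
S\,(\pi_u\ot\id)\Delta^{\rm op}(b)=(\pi'_{1/u}\ot\id)\Delta^{\rm op}(b)\,S\qquad\text{for }b\in B_\cz .
\]
Applying $\epsilon_{\bm s}$ shows that $K=(\id\ot\epsilon_{\bm s})S$ intertwines $B_\cs$. It is nonzero, because $\R_{21}K_1\R=(\id\ot\psi)S\ne0$.
\end{proof}

\subsection{Triangular K-matrices}

Let $\Phi_X^+$ be the set of positive roots supported on $X$, and put $\Psi=\{w\al_j\mid w\in W_X,\ j\notin X\}$. For $\be=w\al_j\in\Psi$ put $x_\be=T_w(x_j)$. This does not depend on $w$, since the stabilizer of $\al_j$ in $W_X$ is generated by the $r_i$ with $a_{ij}=0$.

\begin{defn}
Suppose that $I\setminus X$ is a single $\tau$-orbit. A \emph{chain} is a set $\Theta\subseteq\Psi$ of pairwise orthogonal roots that can be numbered $\be_1,\dots,\be_m$ so that
\begin{equation}\label{chain}
(\ga,\be_k)>0\ \Longrightarrow\ (\ga,\be_l)\ge0\qquad\text{for all }\ga\in\Phi_X^+\text{ and }k<l .
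\end{equation}
If $I\setminus X$ has several orbits, the only chain is the empty set. For $\bm t\in(\K^\times)^\Theta$ put
\[
g(\Theta,\bm t)=\exp_{\be_1}(t_{\be_1}x_{\be_1})\cdots\exp_{\be_m}(t_{\be_m}x_{\be_m}).
\]
\end{defn}

The product does not depend on the numbering. Indeed, two roots that may be placed in either order lie in a common closed chamber of $W_X$. They are then $w\al_j$ and $w\al_{j'}$ with the same $w$ and $a_{jj'}=0$, so their root vectors commute.

\begin{prop}\label{P:tri}
The K-matrices obtained from $K_\cs$ by finitely many moves are exactly the $K_\cs^{g(\Theta,\bm t)}$.
\end{prop}

\begin{proof}
Write $D=K_\cs$. If $I\setminus X$ has several orbits, Lemma \ref{L:lead}(ii) allows moves only at nodes $i\in X$, and these fix $D$. So assume that there is one orbit. Then $D$ preserves weights, and $x_\be\notin\C(D)$ for $\be\in\Psi$, by Lemma \ref{L:lead}(ii). We first record three facts about $i\in X$ and $\be=w\al_j\in\Psi$.
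\begin{enumerate}[label=(\alph*)]
\item If $(\al_i,\be)\le0$, then $T_i(x_\be)=x_{r_i\be}$ and $[y_i,x_\be]=0$. For we may choose $w$ with $w^{-1}\al_i>0$, and then $T_w^{-1}(y_i)\in U_X^-$ commutes with $x_j$.
\item If $(\al_i,\be)=0$, then also $[x_i,x_\be]=0$. This follows by applying $T_i$ to $[y_i,x_\be]=0$.
\item If $(\al_i,\be)>0$, then $[y_i,x_\be]\notin\C(D)$. For put $\be'=r_i\be$ and $d=(\al_i,\be')<0$. Then $T_i^{-1}[y_i,x_\be]=Zk_i$ with $Z=x_{\be'}x_i-q^dx_ix_{\be'}$, and
\[
[Z,y_i]=\frac{1-q^{2d}}{q_i-q_i^{-1}}\,x_{\be'}k_i\notin\C(D).
\]
\end{enumerate}

Let $K=D^{g(\Theta,\bm t)}$. The $\bar\be$ with $\be\in\Theta$ are linearly independent, and the weights of $K$ are nonnegative integer combinations of them. The components of $K$ of weights $0$ and $\bar\be$ are
\begin{equation}\label{comp}
D\qquad\text{and}\qquad t_\be\big(\pi'_{1/u}(x_\be)D-D\pi_u(x_\be)\big)\ne0 .
\end{equation}
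A homogeneous element of $\C(K)$ intertwines each component. Hence $k_i\in\C(K)$ if and only if $\al_i$ is orthogonal to $\Theta$. Also, by (a), (c) and Lemma \ref{L:lead}(ii), $y_i\in\C(K)$ if and only if $i\in X$ and $(\al_i,\be)\le0$ for all $\be\in\Theta$.

So the possible moves are as follows. The move (M1) replaces $\Theta$ by $r_i\Theta$, by (a). This is again a chain, since $r_i$ permutes $\Phi_X^+\setminus\{\al_i\}$. The move (M2) fixes $K$ if $i\in X$, by (b). If $i\notin X$ it places $\al_i$ in front of $\Theta$, which preserves \eqref{chain}. Thus our family is closed under moves.

Conversely, every member is reached, by induction on $m$ and then on the height of $\be_1$. If $\be_1$ is simple, $K$ arises by (M2) from the chain $\Theta\setminus\{\be_1\}$. Otherwise $(\al_i,\be_1)>0$ for some $i\in X$. By \eqref{chain} we have $(\al_i,\be)\ge0$ for all $\be\in\Theta$. Then $r_i\Theta$ is a chain, and $K$ arises from it by (M1).
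\end{proof}

\subsection{The main result}

\begin{thrm}\label{T:main}
Let $A$ be of any affine type and let $V,V'$ be nontrivial irreducible modules.
\begin{enumerate}
\item A datum $(X,\tau,\cs)$ has a nonzero intertwiner $K_\cs$ if and only if it is admissible and compatible with $(V,V')$. The intertwiner is invertible, unique up to a scalar, and can be chosen rational in $u$.
\item Up to scalar factors, the invertible solutions of the reflection equation \eqref{RE} are exactly the maps
\[
K(u)=\pi'_{1/u}\big(g(\Theta,\bm t)\big)\,K_\cs(u)\,\pi_u\big(g(\Theta,\bm t)\big)^{-1},
\]
where the datum is admissible and compatible, $\Theta$ is a chain and $\bm t\in(\K^\times)^\Theta$.
\item Distinct tuples $(X,\tau,\cs,\Theta,\bm t)$ give solutions that are not proportional.
\end{enumerate}
\end{thrm}

\begin{proof}
Part (i) combines Lemma \ref{L:lead} with Propositions \ref{P:adm} and \ref{P:exist}. The maps in (ii) are K-matrices by Propositions \ref{P:RE} and \ref{P:tri}. Conversely, every K-matrix is obtained by moves from some $K_\cs$, by Propositions \ref{P:red} and \ref{P:QP}. So it has the stated form by (i) and Proposition \ref{P:tri}.

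For (iii), suppose first that $P^\theta\ne P$. Then $K$ has the weights $\theta\mu-\mu$ of $J$, where $\mu$ runs through the weights of $V$. They are not all zero and, counted with multiplicity, they add up to zero. So the weights of $K$ do not lie in a pointed cone. If $P^\theta=P$ they do, and the indecomposable nonzero ones are the $\bar\be$ with $\be\in\Theta$. In either case $K$ determines $K_\cs$, hence the datum by Lemma \ref{L:lead}(iii). It then determines $\Theta$, since $\deg\be=1$, and $\bm t$ by \eqref{comp}.
\end{proof}

\section{The vector representation}\label{S:vec}

Now let $V=V'$ be the vector representation of \cite[\S4]{RV1}. Its weight spaces are one-dimensional, spanned by vectors $\vv_\mu$.

\begin{exam}
In type ${\rm A}^{(1)}_3$ take $X=\{1,3\}$ and $\tau=(02)$. Then $K_\cs$ is diagonal, with entries $\kappa-u,\ \kappa-u,\ \kappa-u^{-1},\ \kappa-u^{-1}$ for some $\kappa\in\K^\times$. The chain $\{r_1\al_2,r_1\al_0\}$ gives the solutions
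\[
K_\cs(u)+(u-u^{-1})(t\,E_{13}+t'E_{42}),\qquad t,t'\in\K^\times .
\]
The pairs $\{1,3\}$ and $\{2,4\}$ cross, whereas the pairs in the triangular normal form of \cite{RV2} are nested. These solutions therefore seem to be missing from that list.
\end{exam}

A \emph{generalized cross matrix} is one whose nonzero entries lie on the diagonal or on the graph of a single involution. We call a datum \emph{quasistandard} if $s_j\ne0$ only when $\bar\al_j=\mu-\theta\mu$ for some weight $\mu$ of $V$. These nodes $j$ are the ones displayed after \cite[Def.~9.5]{RV1}.

\begin{crl}\label{C:conj}
Let $A$ be of type ${\rm B}^{(1)}_{n\ge3}$, ${\rm C}^{(1)}_{n\ge2}$ or ${\rm D}^{(1)}_{n\ge4}$. Let $K$ be a K-matrix that is symmetric up to conjugation by a diagonal matrix. Then $K$ is proportional to some $K_\cs$, and the following are equivalent:
\begin{enumerate}[label={\rm(\alph*)}]
\item every row and column of $K$ has at most two nonzero entries;
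\item $K$ is a generalized cross matrix;
\item the datum is quasistandard.
\end{enumerate}
\end{crl}

\begin{proof}
The set of weights of $K$ is stable under negation, so $\Theta=\emptyset$ in Theorem \ref{T:main}. By Lemma \ref{L:lead}, $\theta$ permutes the weights of $V$, which are the $\pm\varepsilon_a$ and, in type B, zero. Moreover $K_{\theta\mu,\mu}\ne0$ for all $\mu$. Clearly (b) implies (a).

\emph{{\rm(c)} implies {\rm(b)}.} Let $K_{\nu\mu}\ne0$. Since $K$ commutes with $\K[P^\theta]$, we have $\nu+\theta\nu=\mu+\theta\mu$. If this weight is nonzero, then $\nu\in\{\mu,\theta\mu\}$. It remains to show that $K$ preserves the span of $\vv_{\pm\varepsilon_a}$ whenever $\theta\varepsilon_a=-\varepsilon_a$, and also the span of the other basis vectors. Let $H$ act by $-1$ on the former span and by $1$ on the latter. The coefficient of $\varepsilon_a$ in any $\mu-\theta\mu$ is even. So by (c), conjugation by $H$ changes each generator of $B_\cs$ at most by a sign. Thus $HKH$ is an intertwiner with the same leading coefficient $J$, and $HKH=K$.

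\emph{{\rm(a)} implies {\rm(c)}.} Write $\tl K=J\,Y$ with $Y=1+zY_1+\cdots$. Then $Y$ commutes with $U_X$, and for $i\notin X$
\begin{equation}\label{Y}
Y\big(z^{-1}y_i-s_ik_i^{-1}+z\phi(y_i)\big)=\big(z^{-1}y_i-s_ik_i+z\phi^{-1}(y_i)\big)Y .
\end{equation}
The coefficient of $z^0$ and Lemma \ref{L:Schur} give $Y_1=-\sum_is_i(q_i-q_i^{-1})x_i$, up to an added scalar. Also $K(1/u)K(u)$ commutes with $B_\cs$, so it is a scalar by the argument of Lemma \ref{L:lead}. Suppose that $s_j\ne0$ and that $\bar\al_j$ is not of the form $\mu-\theta\mu$. Since $\theta\bar\al_j=-\bar\al_j$, there are two cases.

In the first, $A$ is of type B and $\bar\al_j=\mu$ is a weight of $V$. The terms $J$ and $Jx_j$ show that $K_{00}$ and $K_{0,-\mu}$ are nonzero, so they fill row $0$. The $(0,\mu)$ entry of $K(1/u)K(u)$ is then $K_{0,-\mu}(1/u)K_{-\mu,\mu}(u)\ne0$, a contradiction.

In the second, $\bar\al_j=\mu-\nu$ with orthogonal nonzero weights $\mu,\nu$, both negated by $\theta$. The terms $J$ and $Jx_j$ show that row $\nu$ is filled by the columns $-\nu,-\mu$, and row $-\mu$ by the columns $\mu,\nu$. The $(\nu,\mu)$ and $(-\mu,-\nu)$ entries of $K(1/u)K(u)$ vanish, which forces $K_{-\nu,\mu}\ne0$ and $K_{\mu,-\nu}\ne0$. Now the rows and columns $\pm\mu,\pm\nu$ are all full. So $K$ exchanges $\langle\vv_\mu,\vv_\nu\rangle$ with $\langle\vv_{-\mu},\vv_{-\nu}\rangle$ and preserves the span of the other basis vectors. The same holds for $J$, so $Y$ commutes with $k_{\mu+\nu}$.

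Let $i$ be a neighbour of $j$; it does not lie in $X$. After replacing $(\mu,\nu)$ by $(-\nu,-\mu)$ if necessary, we have $(\al_i,\mu)=0<(\al_i,\nu)$. The three terms on each side of \eqref{Y} then have distinct weights under $k_{\mu+\nu}$. Hence $Y\phi(y_i)=\phi^{-1}(y_i)Y$. The coefficients of $z^0$ and $z^1$ show that $Y_1$, and so its weight component $x_j$, commutes with $\phi(y_i)$ on $V$. Conjugating by $J$, we find that $y_jk_j^{-1}$ commutes with $y_i$ on $V$. This is false, because $y_i\vv_\mu=0$ while $y_iy_j\vv_\mu\ne0$.
\end{proof}

\begin{rmk}
In types B, C and D the twisted equation is equivalent to the untwisted one \cite[Lem.~6.1]{RV1}. In type A with $V'=V$, the identity $\nu+\theta\nu=\mu+\theta\mu$ always forces $\nu\in\{\mu,\theta\mu\}$, and every datum is quasistandard. So (a)--(c) all hold for every symmetric K-matrix. The twisted equation in type A is solved in \cite{RV2}, and its only solution not of quasistandard type has no zero entries. Together with Corollary \ref{C:conj}, this proves \cite[Conj.~9.7]{RV1}, read as the statement that the invertible solutions in question are the intertwiners of quasistandard QP algebras.
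\end{rmk}

\section{Outlook}

Theorem \ref{T:main} describes $K_\cs$ as the unique solution of an explicit linear system. We have not rederived the closed formulas that \cite[Thm.~9.3]{RV1} gives for some of these matrices, and closed formulas for general $V$ remain to be found. Non-invertible solutions lie outside the theorem, since invertibility is essential in Proposition \ref{P:gen}. Their classification is a natural next problem.

\end{document}
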